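\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Sch}{\mathcal S}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Effective equidistribution of translates of submanifolds]{Effective equidistribution of translates of curves and submanifolds in all quotients of $SL_2(\R)^d$}
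\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any lattice in $G=SL_2(\R)^d$, arithmetic or not, and let $S$ be a connected real-analytic submanifold, of any dimension, of a maximal horospherical subgroup $U^+\cong\R^d$. We prove that the expanding translates of $S$ equidistribute in $G/\Gamma$ with a power saving, provided that on $S$ no coordinate is constant or a M\"obius function of another. For $\Gamma=SL_2(\Z)^d$ this condition is necessary.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $G=SL_2(\R)^d$, let $\Gamma$ be a lattice in $G$, and let $\mu$ be the invariant probability measure on $X=G/\Gamma$. Write
\[
a(y)=\begin{pmatrix}\sqrt y&0\\0&1/\sqrt y\end{pmatrix},\qquad
u(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},
\]
and put $a_y=(a(y),\dots,a(y))$ and $u_t=(u(t_1),\dots,u(t_d))$. For $y<1$ the group $U^+=\{u_t\}$, which we identify with $\R^d$, is the expanding horospherical subgroup of $a_y$. By mixing, the translates by $a_y$ of an open piece of a $U^+$-orbit equidistribute as $y\to0$.

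Shah \cite{ShahICM} asked which submanifolds of a horospherical subgroup share this property, and he settled the case of curves in $SO(n,1)$ \cite{Shah}. For products of rank one groups the qualitative problem is now well understood, through the work of L.~Yang \cite{LY}, P.~Yang \cite{PY} and Shin \cite{Shin}. These results rest on Ratner's theorem and give no rate.

Ubis \cite{Ubis} obtained a power saving for $\Gamma=\Gamma_0^d$. His submanifolds must be ``totally curved'' and of codimension less than $r^4d/700^2$, where $r\le1/2$ is a lower bound for the first Laplace eigenvalue of $\Gamma_0$. For a proper submanifold this forces $d>7\cdot10^6$. Since then, Lindenstrauss, Mohammadi and Wang \cite{LMW} have proved a polynomially effective Ratner theorem for $d=2$ when $\Gamma$ is arithmetic, with a variant for lattices with algebraic entries. Lindenstrauss, Mohammadi and L.~Yang \cite{LMY} have announced, with an outline of the proof, its extension to arithmetic lattices for every $d$. These theorems concern orbits of one-parameter subgroups, and they do not cover a typical $\Gamma_0$.

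Here we remove the restrictions on the codimension and on the lattice, and we replace total curvature by the following condition.

\begin{definition}[M\"obius-free submanifold]
Let $d\ge2$. A connected real-analytic submanifold $S\subset\R^d$ is \emph{M\"obius-free} if for all $i\ne j$ the functions $1,t_i,t_j,t_it_j$ are linearly independent on $S$. Equivalently, on $S$ no coordinate is constant or a M\"obius function of another.
\end{definition}

Examples are the curve $(t,t^2,\dots,t^d)$ and the plane $t_3=t_1+t_2$ in $\R^3$. Let $\|g\|$ be the largest operator norm of the coordinates $g_j$ of $g\in G$. Give $X$ the distance induced by a right-invariant product Riemannian metric, and let $\|f\|$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$. This is dominated by the Sobolev norms of \cite{Ubis}.

\begin{theorem}[Main result]\label{main}
Let $\Gamma$ be any lattice in $SL_2(\R)^d$, let $S$ be M\"obius-free, and let $\lambda_S$ be a probability measure on $S$ with $C_c^\infty$ density. There is $c>0$, depending on $\Gamma$, $S$ and the support of $\lambda_S$, such that
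\[
\Big|\int_S f(a_yu_tx_0)\,d\lambda_S(t)-\int_Xf\,d\mu\Big|\ll_{\Gamma,\lambda_S}y^c\|f\|
\]
for all $0<y<1$, all bounded Lipschitz $f$, and all $x_0=g_0\Gamma$ with $\|g_0\|\le y^{-c}$.
\end{theorem}

For the lattices of \cite{Ubis} we obtain more.

\begin{theorem}[Product lattices]\label{prod}
Let $\Gamma=\Gamma_1\times\dots\times\Gamma_d$ with each $\Gamma_j$ a lattice in $SL_2(\R)$. Then $c$ depends on $\Gamma$ only through a lower bound for the first Laplace eigenvalues of the $\Gamma_j$. Moreover, Theorem \ref{main} holds with $a_y$ replaced by any $(a(y_1),\dots,a(y_d))$ with $\max_jy_j=y$.
\end{theorem}

The submanifolds of \cite{Ubis} are M\"obius-free. For $\Gamma=SL_2(\Z)^d$, a submanifold that is not M\"obius-free fails to equidistribute for some $x_0$. Both facts are proved in Proposition \ref{sharp}. Our exponents are small, and when $\Gamma$ has an irreducible factor of higher rank they come from a limiting argument and are not computed. We treat unequal rates only for product lattices.

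The proof reduces at once to curves. After a normalization in the spirit of \cite{Shah}, a translated curve follows a diagonal horocycle for a long time, and it drifts away at a speed governed by the Schwarzian derivatives of its coordinates. There are then two cases.

If $X$ has a factor of rank one, a van der Corput argument as in \cite{Ven,Ubis} shows that a badly distributed curve often visits a set that is sparse along $U^+$. An induction on scales shows that few horocycles can do so. This is a quantitative form of the shearing in Ratner's work on joinings \cite{Rat}. The Schwarzian derivative then produces too many such horocycles. No closing lemma is used, which is why the lattice may be arbitrary.

Otherwise $\Gamma$ is arithmetic. Here one could start from the theorem announced in \cite{LMY}, but we give an independent proof. Failure of equidistribution produces a small subset of $(\mathbb P^1)^d$ that contains much of the circle through many of its triples of points. Such a set must concentrate near a M\"obius relation. We exclude this with a closing argument modelled on \cite{EMV,LMW} and a linearization in the style of \cite{DM,LMMS}. The small set is found through entropy, whose use in this subject goes back to \cite{MT}. Lemma \ref{twoineq} is an entropy form of the subcritical projection estimates of \cite{BH,LMY}, and Proposition \ref{circles} takes the place of their projection theorems.

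\emph{Notation.} Functions are real-valued, $\mu(f)=\int f\,d\mu$, and $X(Y)=\{g\Gamma:\|g\|\le Y\}$. The diagonal copy of $SL_2(\R)$ in $G$ is $H$, and $h_\tau,n_b\in H$ correspond to $u(\tau),n(b)$. Its Lie algebra has the standard basis $\se,\sh,\sff$, with $n_b=\exp(b\se)$ and $h_\tau=\exp(\tau\sff)$. For $q\in\R^d$, products such as $q\se\in\mathfrak g=\mathrm{Lie}(G)$ are taken coordinatewise. Implied constants may depend on $\Gamma$, and the parameters $Q,K,R$ are always large enough to absorb them. Exponents $O(1)$ depend only on $d$ and on the number $\kappa$ of Lemma \ref{mix}, except in Sections \ref{s:arith} and \ref{s:entropy}, where they may depend on $\Gamma$. We often use that $g$ acts on $X$ with Lipschitz constant $O(\|g\|^2)$, and that $\Gamma$ has $O(Y^{2d})$ elements of norm at most $Y$.

\section{Mixing and discrepancy}

A subgroup of finite index in $\Gamma$ is a product of irreducible lattices, and our statements descend from finite covers. So we assume that $X=\prod_\alpha X_\alpha$, where each \emph{factor} $X_\alpha$ is an irreducible quotient of some $SL_2(\R)^{d_\alpha}$. We call $d_\alpha$ its rank. The next lemma is the strong spectral gap \cite{KS}; for the passage to Lipschitz functions see \cite[Appendix]{KM96}.

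\begin{lemma}[Mixing]\label{mix}
There is $0<\kappa\le1/2$ such that on each factor
\[
\mu\big((f_1\circ g)f_2\big)-\mu(f_1)\mu(f_2)\ll\|g\|^{-\kappa}\|f_1\|\|f_2\|.
\]
In rank one, $\kappa$ depends only on a lower bound for the first Laplace eigenvalue.
\end{lemma}

A \emph{null product} on $X$ is a function $\prod_\alpha f_\alpha(x_\alpha)$ with $\|f_\alpha\|\le1$ and $\mu(f_\alpha)=0$ for all $\alpha$. Applying the lemma to one factor at a time, we get
\begin{align}
\mu\big((f\circ u_v)f\big)&\ll|v|^{-\kappa}&&\text{for null products $f$},\label{m1}\\
\Big\|\frac1L\int_0^Lf\circ h_\tau\,d\tau-\mu(f)\Big\|_{L^2}^2&\ll L^{-\kappa}\|f\|^2&&\text{for all $f$},\label{m2}\\
\mu(X\setminus X(Y))&\ll Y^{-\kappa}.\label{m3}
\end{align}
For \eqref{m3}, take $f_1$ equal to $1$ off $X_\alpha(Y)$ and to $0$ on $X_\alpha(Y/2)$, take $f_2$ a fixed bump, and choose $\|g\|\asymp Y$ with $(f_1\circ g)f_2=0$.

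\begin{definition}[Discrepancy]
For a path $x:I\to X$ on an interval of length at most $1$, let $\D(x)$ be the supremum of $|\int_J(f(x(t))-\mu(f))\,dt|$ over all intervals $J\subset I$ and all $\|f\|\le1$.
\end{definition}

\begin{lemma}[Test functions]\label{test}
\textup{(a)} If $V$ is bounded by $Y$ and $Y$-Lipschitz on $I\times X$, then $\int_J\big(V(t,x(t))-\mu(V(t,\cdot))\big)dt\ll Y\D(x)^{1/2}$.

\textup{(b)} If $\D(x)>1/Q$, then $\int_Jf(x(t))\,dt\ge Q^{-O(1)}$ for some interval $J$ and some null product $f$ on a nonempty subproduct of $\prod X_\alpha$.
\end{lemma}
\begin{proof}
For (a), cut $J$ into $\lceil\D(x)^{-1/2}\rceil$ equal intervals and freeze the first variable on each.

For (b), let $\epsilon=Q^{-2}$. By \eqref{m3}, each $X_\alpha$ has a partition of unity into $Q^{O(1)}$ functions $\chi_{\alpha,i}$ of norm $Q^{O(1)}$, such that $\mu(\chi_{\alpha,0})\le\epsilon$ and the others are supported in balls of radius $\epsilon$. A function of norm at most $1$ differs by $O(\epsilon+\sum_\alpha\chi_{\alpha,0})$ from a combination of the products $\prod_\alpha\chi_{\alpha,i_\alpha}$ with bounded coefficients. So one of these products, or one of the $\chi_{\alpha,0}$, has discrepancy at least $Q^{-O(1)}$. Write each of its factors as a constant plus a function of mean zero, expand, and normalize.
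\end{proof}

\begin{lemma}[Translates of horocycles]\label{horo}
Let $d=1$, $I\subset[-Q,Q]$ and $x_0\in X(Q)$. The path $a(y)u(t)x_0$ has discrepancy at most $Q^{O(1)}y^c$, with $c=c(\kappa)>0$.
\end{lemma}
\begin{proof}
This is Margulis's thickening argument. Let $\psi$ be $1_J$ smoothed at scale $\epsilon$, and let $\rho$ be a bump of mass $1$ at scale $\epsilon$. The image of $\rho(b)\rho(\theta)\psi(t)\,db\,d\theta\,dt$ under the map $(b,\theta,t)\mapsto n(b)a(e^\theta)u(t)x_0$ has a density of norm $(Q/\epsilon)^{O(1)}$. Let $\|f\|\le1$ and $\mu(f)=0$. Since $a(y)n(b)=n(yb)a(y)$, the integral of $f\circ a(y)$ against this density is $\int_Jf(a(y)u(t)x_0)\,dt+O(\epsilon)$. By Lemma \ref{mix} it is also $\ll(Q/\epsilon)^{O(1)}y^{\kappa/2}$. Take for $\epsilon$ a small power of $y$.
\end{proof}

We also need two elementary sublevel estimates. The first is Remez's inequality: a polynomial of degree $m$ that is bounded by $\epsilon$ on a subset of $[-1,1]$ of measure $\eta$ has coefficients $O_m(\epsilon\eta^{-m})$. The second says that if $\chi$ is a vector-valued function on $I$, with $|I|\le1$, $\|\chi''\|\le Y$ and $Y\ge1$, then
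\begin{equation}\label{cross}
|\{t\in I:\|\chi(t)\|\le\epsilon,\ \|\chi'(t)\|\ge1/Y\}|\ll Y^3\epsilon .
\end{equation}
Indeed, on an interval of length $1/(2Y^2)$ that meets this set, the component of $\chi'$ in some fixed direction is at least $1/(2Y)$.

\section{From submanifolds to curves}

Let $\Sch\varphi=\varphi'''/\varphi'-\frac32(\varphi''/\varphi')^2$ be the Schwarzian derivative. It vanishes identically exactly for M\"obius maps, and $\Sch(\varphi\circ\sigma)=\sigma'^2\,(\Sch\varphi)\circ\sigma+\Sch\sigma$.

\begin{definition}[Regular curve]
A $C^4$ curve $\varphi:I\to\R^d$ with $|I|\le1$ is \emph{$Q$-regular} if on $I$ we have $|\varphi_j^{(k)}|\le Q$ for $0\le k\le4$, $|\varphi_j'|\ge1/Q$, and $|\Sch\varphi_i-\Sch\varphi_j|\ge1/Q$ for $i\neq j$.
\end{definition}

\begin{theorem}[Main result for curves]\label{curves}
There is $A=A(\Gamma)$ such that $\D(a_yu_\varphi x_0)\le1/Q$ whenever $Q$ is large, $\varphi$ is $Q$-regular, $x_0\in X(Q)$ and $y\le Q^{-A}$. If all factors have rank one, then $A$ depends only on $d$ and $\kappa$, and $a_y$ may be replaced by $(a(y_1),\dots,a(y_d))$ with $\max y_j=y$.
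\end{theorem}

Since $Q$ can be enlarged, the conclusion improves to $\D\le y^{1/A}$, and it suffices to prove it for $y=Q^{-A}$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{prod}, assuming Theorem \ref{curves}]
We may assume that $\lambda_S$ is the image of $\psi(\theta)\,d\theta$, with $\psi\in C_c^\infty$, under an analytic chart $\Theta$ defined on a ball in $\R^m$. For a cubic polynomial map $p:\R\to\R^m$ with $p(0)=0$, consider the curve $\varphi(t)=\Theta(\theta+p(t))$ and the quantities
\[
\varphi_j'(0),\qquad W_{ij}=\big(\varphi_i'^2\varphi_j'^2(\Sch\varphi_i-\Sch\varphi_j)\big)(0)\quad(i<j).
\]
They are analytic in $(\theta,p)$, and none vanishes identically. For $\varphi_j'(0)$ this holds because $\Theta_j$ is not constant. If $d\Theta_i$ and $d\Theta_j$ are independent somewhere, the first three derivatives of $\varphi_i$ and $\varphi_j$ can be prescribed there, so $W_{ij}\not\equiv0$. Otherwise $\Theta_j=\chi(\Theta_i)$ on some open set, with $\chi'\ne0$, and $\Sch\varphi_j-\Sch\varphi_i=\varphi_i'^2\,\Sch\chi(\varphi_i)$. If this vanished identically then $\chi$ would be a M\"obius map, and the relation would extend to $S$ by analyticity.

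Fix $p$ such that the product $\Delta(\theta)$ of these quantities is not identically zero. Let $Q=y^{-1/A}$, $\epsilon=Q^{-1/2}$, $\|f\|\le1$ and $F(\theta)=f(a_yu_{\Theta(\theta)}x_0)-\mu(f)$. Then
\[
\int F\psi\,d\theta=\int\psi(\theta)\,\frac1\epsilon\int_0^\epsilon F(\theta+p(t))\,dt\,d\theta+O(\epsilon).
\]
If $|\Delta(\theta)|\ge\sqrt\epsilon$, then $\varphi$ is $Q$-regular on $[0,\epsilon]$, so the inner average is at most $1/(Q\epsilon)=\epsilon$ in size. The other $\theta$ in the support of $\psi$ have measure $O(\epsilon^{c'})$ for some $c'>0$, by the sublevel estimate for analytic functions (see \cite[Section 5]{Ubis}).
\end{proof}

\begin{proposition}[The hypothesis on $S$]\label{sharp}
Suppose the connected analytic submanifold $S$ is not M\"obius-free. If $\Gamma=SL_2(\Z)^d$, then for some $x_0$ the translates of $\lambda_S$ do not converge to $\mu$. If the codimension $n$ of $S$ is less than $d/2$, then $S$ is not totally curved in the sense of \cite{Ubis}.
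\end{proposition}
\begin{proof}
On $S$ we have $t_j=M(t_i)$, with $M$ constant or M\"obius. If $M$ is constant, the $j$th marginal of each translate is a point mass. Otherwise we may assume that $M'>0$, since conjugation by $\mathrm{diag}(1,-1)$ preserves $SL_2(\Z)$ and changes the sign of $t_j$. Then there is $k\in SL_2(\R)$ with $u(t_i)k=n(b(t_i))a(M'(t_i))u(t_j)$ on $S$, for a continuous function $b$. Take $x_{0,i}=kx_{0,j}$. Every limit of the translates is carried by the $\mu$-null set of those $x$ with $x_i\in a(\R_{>0})x_j$.

For the second claim, the component of the second fundamental form along the gradient of $t_j-M(t_i)$ is a multiple of $dt_i^2$. Its kernel has dimension at least $d-n-1\ge n$ at every point, which total curvature forbids.
\end{proof}

The rest of the paper proves Theorem \ref{curves}. Conjugating some coordinates of $\Gamma$ by $\mathrm{diag}(1,-1)$, we may assume that all $\varphi_j'>0$. The \emph{frame} $\Phi=\Phi_\varphi:I\to G$ of $\varphi$ has coordinates $n(-\varphi_j''/2\varphi_j')\,a(\varphi_j')\,u(\varphi_j)$. The rows of this matrix are $\xi'$ and $\xi=(\varphi_j,1)/\sqrt{\varphi_j'}$, and $\xi''=-\frac12(\Sch\varphi_j)\xi$. Hence, for increasing $\sigma$,
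\begin{equation}\label{frame}
\Phi'=(\sff+q\se)\Phi\quad\text{with }q_j=-\tfrac12\Sch\varphi_j,\qquad
\Phi_{\varphi\circ\sigma}=n_{-\sigma''/2\sigma'}\,a_{\sigma'}\,(\Phi_\varphi\circ\sigma).
\end{equation}
Put $z(t)=a_y\Phi(t)x_0$. It differs from $a_yu_{\varphi(t)}x_0$ by an element of $G$ whose norm and derivative are $Q^{O(1)}$. By Lemma \ref{test}(a), the assertion of Theorem \ref{curves} for $a_y$ is therefore equivalent to the same assertion for $z$, with $A$ changed by a factor $O(1)$. The same lemma lets us take $\varphi_1$ as the parameter, after cutting the curve into $O(Q)$ pieces; these are $Q^{O(1)}$-regular. So we may assume that $\varphi_1(t)=t$.

\begin{lemma}[Frames follow horocycles]\label{follow}
Let $|q|\le Y$, $t,t+y\tau\in I$ and $Yy^2(1+|\tau|)^3\le1$. Then $a_y\Phi(t+y\tau)=\omega h_\tau a_y\Phi(t)$ with $\|\omega-1\|\ll Yy^2(1+|\tau|)^3$.
\end{lemma}
\begin{proof}
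Let $\lambda=y(1+|\tau|)$. The function $g(s)=a_\lambda\Phi(t+\lambda s)\Phi(t)^{-1}a_\lambda^{-1}$ solves $g'=(\sff+\lambda^2q\se)g$, so $g(s)=(1+O(Y\lambda^2))h_s$ for $|s|\le1$. Now conjugate by $a_{y/\lambda}$.
\end{proof}

Finally, we identify $Y\in\mathfrak g$ with the $\R^d$-valued quadratic polynomial $p(\tau)$ given by the lower left entries of $\Ad(h_\tau)Y$. This is a linear isomorphism, and
\begin{equation}\label{ad}
\Ad(a_{1/P}h_\tau)Y=P\,p(\tau)\,\sff+\tfrac12p'(\tau)\,\sh-\tfrac1{2P}\,p''\,\se .
\end{equation}

\section{Rank one case: sparse sets}\label{s:sparse}

We argue by induction on the number of factors. Lemma \ref{horo} covers $d=1$. In this section and the next we assume that $X=X_1\times X'$ with $X_1$ of rank one, and that the assertion for $z$ holds on all proper subproducts with exponent $A'\ge1$.

\begin{definition}[Sparse set]
A closed set $\B\subset X_1\times X'(1/r)$ is \emph{$(K,R,r)$-sparse} if, for every $x\in X$, the vectors $v\in\{0\}\times\R^{d-1}$ with $|v|\le R$ and $\dist(u_vx,\B)\le2r$ can be covered by $K$ unit balls.
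\end{definition}

\begin{proposition}[Correlation produces a sparse set]\label{getsparse}
There is $C=O(1)$, $C\ge2$, with the following property. Let $\varphi$ be $Q$-regular, $x_0\in X(Q)$, $R\ge Q^C$ and $y\le R^{-CA'}$. Suppose $\int_Jf(z(t))\,dt\ge1/Q$ for a null product $f$ on $X$. Then $|\{t:z(t)\in\B\}|\ge1/(4Q)$ for some $(Q^C,R,R^{-C})$-sparse set $\B$.
\end{proposition}
\begin{proof}
Write $f(x)=f_1(x_1)f_2(x')$. Let $L=R^{(3d+5)/\kappa}$, and let $\mathsf A$ be the operator of averaging over $h_\tau$, $0\le\tau\le L$. By Lemma \ref{follow}, replacing $f$ by $\mathsf Af$ changes the integral by $O(yL+Q^{O(1)}y^2L^3)$. So $\mathsf Af(z(t))\ge1/(2Q)$ on a set of measure at least $1/(3Q)$.

For $v\in\R^{d-1}$ let $\Psi_v=(f_2\circ u_v)f_2$. Call $x'\in X'(R)$ \emph{generic} if $|\mathsf A\Psi_v(x')-\mu(\Psi_v)|\le Q^{-3}$ for all $|v|\le2R$. For such $v$, the function $|\mathsf A\Psi_v-\mu(\Psi_v)|^2$ has norm $O(R^2L^2)$, and by \eqref{m2} it has mean $O(R^4L^{-\kappa})$. By the induction hypothesis, its integral along the projection of $z$ to $X'$ is at most $R^{-3d}$. Now $\sup|\Psi_v-\Psi_{\tilde v}|\ll|v-\tilde v|$, so genericity can be tested on a $1/R$-net of $O(R^{2d-2})$ vectors. By Chebyshev's inequality, \eqref{m3} and the induction hypothesis, the projection of $z(t)$ is generic outside a set of measure $O(Q^{-2})$. Thus
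\[
\B=\{x:\ x'\text{ is generic and }\mathsf Af(x)\ge1/(2Q)\}
\]
is visited for a time at least $1/(4Q)$.

Let $x\in X$, and let $v_1,\dots,v_M\in\{0\}\times\R^{d-1}$ be $Q^{3/\kappa}$-separated, with $|v_m|\le R$ and $\dist(u_{v_m}x,\B)\le2R^{-C}$. In $L^2([0,L],d\tau/L)$ consider $\phi_0(\tau)=f_1(u(\tau)x_1)$ and $\phi_m(\tau)=f_2(h_\tau u_{v_m}x')$. We have $\langle\phi_0,\phi_m\rangle=\mathsf Af(u_{v_m}x)\ge1/(3Q)$. By genericity and \eqref{m1},
\[
\langle\phi_m,\phi_l\rangle=\mathsf A\Psi_{v_m-v_l}(u_{v_l}x')\ll Q^{-3}\qquad(1\le l<m).
\]
Hence $(M/3Q)^2\le\|\sum_{m\ge1}\phi_m\|^2\le M+O(M^2Q^{-3})$, so $M\ll Q^2$. Taking a maximal separated family shows that $\B$ is sparse.
\end{proof}

Sparseness is a statement about one range of scales. The next result carries it to all scales.

\begin{proposition}[Few horocycles visit a sparse set]\label{few}
Let $\B$ be $(K,R,r)$-sparse with $r\le1/R$. For $w_1\in X_1$, let $W(w_1,L,\eta)$ be the set of $w\in\{w_1\}\times X'$ such that
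\[
|\{\tau\in[0,1]:\dist(a_{1/L}h_\tau w,\B)\le r\}|\ge\eta .
\]
If $1\le L\le R^k$ with $k\ge1$, this set is covered by $r^{-O(1)}(2^kK/\eta)^{O(k)}$ balls of radius $1/L$.
\end{proposition}
\begin{proof}
Let $N(L,\eta)$ be the largest size of a $1/L$-separated subset of any $W(w_1,L,\eta)$. For $L\le r^{-4}$ the set lies in $\{w_1\}\times X'(r^{-4})$, so $N(L,\eta)\le r^{-O(1)}$. With $P=\lfloor R^{1/3}\rfloor$, it therefore suffices to prove
\begin{equation}\label{step}
N(LP,\eta)\le(K/\eta)^{O(1)}N(L,\eta/2)\qquad(L\ge r^{-3})
\end{equation}
and to apply this at most $4k$ times. Let $W=W(w_1,LP,\eta)$.

For $0\le i<P$ put $b_i=a_{1/P}h_{i/P}$, so that $a_{1/LP}h_{(i+\tau)/P}=a_{1/L}h_\tau b_i$. Each $w\in W$ satisfies $b_iw\in W(b_iw_1,L,\eta/2)$ for at least $\eta P/2$ values of $i$. The map $b_i^{-1}$ is $O(P)$-Lipschitz. So, for a suitable constant $C_0$, a $C_0P/L$-separated subset of $W$ has at most $2N(L,\eta/2)/\eta$ elements. Thus $W$ is covered by that many balls of radius $C_0P/L$, with centres in $W$.

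Take one of these balls, with centre $w$, and $M$ points $\exp(Y_m)w$ of $W$ in it that are $1/LP$-separated. Here $Y_m\ll P/L$ has first coordinate zero. Let $v_m$ be $LP$ times the polynomial attached to $Y_m$. These polynomials have coefficients $O(P^2)$ and mutual distances $\gg1$. By \eqref{ad}, the conjugate of $\exp Y_m$ by $a_{1/LP}h_\tau$ is the matrix $u_{v_m(\tau)}+O(P/L)$. Hence
\[
\dist\big(a_{1/LP}h_\tau\exp(Y_m)w,\ u_{v_m(\tau)}a_{1/LP}h_\tau w\big)\ll P^3/L\le r^2 .
\]
For each $\tau$, consider the indices $m$ for which the first of these two points is within $r$ of $\B$. By sparseness the corresponding $v_m(\tau)$ lie in $K$ unit balls. By Cauchy--Schwarz,
\[
\sum_{m,l}|\{\tau\in[0,1]:|v_m(\tau)-v_l(\tau)|\le2\}|\ge\eta^2M^2/K .
\]
For any $D\ge1$, only $O(MD^{3d})$ pairs have coefficients within $D$ of each other. Every other pair contributes $O(D^{-1/2})$ by Remez's inequality. Taking $D=(K/\eta^2)^3$ gives $M\le(K/\eta)^{O(1)}$, and \eqref{step} follows.
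\end{proof}

\section{Rank one case: the Schwarzian derivative}

\begin{proposition}[Regular curves avoid sparse sets]\label{avoid}
There is $B=O(1)$ with the following property. Let $\varphi$ be $K$-regular with $\varphi_1(t)=t$, let $x_0\in X(K)$, and let $\B$ be $(K,K^B,r)$-sparse with $r\le K^{-B}$. If $K^{-\log K}\le y\le r^B$, then $\E=\{t:z(t)\in\B\}$ has measure at most $1/K$.
\end{proposition}
\begin{proof}
Suppose $|\E|>1/K$, and write $x_0=g\Gamma$ with $\|g\|\le K$. Let $\ell=y^{c_0}$, where $c_0=c_0(d)$ is small. We choose $B$ after $c_0$, so $K$ and $1/r\le y^{-1/B}$ are bounded by arbitrarily small powers of $1/\ell$.

\emph{Step 1: many arcs with the same first coordinate.}
By Fubini, the $t$ with $[t-\ell,t+2\ell]\subset I$ and $|\E\cap[t,t+\ell]|\ge\ell/(4K)$ form a set of measure at least $1/(2K)$. By Lemma \ref{horo} and \eqref{m3}, at least half of them satisfy $a(\ell)u(t)g_1\Gamma_1\in X_1(1/r)$. So, on a subset of measure at least $r^{O(1)}$, this point lies within $r^2$ of one fixed $w_1\in X_1$. For each $t$ in this subset there is
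\[
k=n(b)a(e\ell)u(t^*),\qquad b,\ e-1,\ (t^*-t)/\ell=O(r^2),\qquad kg_1\Gamma_1=w_1 .
\]
Since $k$ determines $t^*$, we obtain at least $r^{O(1)}/\ell$ different elements $k$. If two of them have $|b-\tilde b|\le\ell$, then $k^{-1}\tilde k$ is an element of $g_1\Gamma_1g_1^{-1}$ of norm $K^{O(1)}$. So at most $K^{O(1)}$ of them have $b$ in a given interval of length $\ell$. We can therefore select $k_1,\dots,k_M$ with
\[
M\ge r^{O(1)}/\ell,\qquad|b_m-b_l|\ge\ell/r\quad(m\ne l).
\]

For $0\le s\le1$ put $\sigma_m(s)=t_m^*+e_m\ell s/(1+b_ms)$, and let $\zeta_m$ be the frame of $\varphi\circ\sigma_m$. The set $\sigma_m^{-1}(\E)$ has measure at least $1/(5K)$. By \eqref{frame}, the first coordinate of $\zeta_m(s)$ is $u(s)k_m$. Hence that of $\zeta_m(s)x_0$ is $u(s)w_1$, for every $m$. With $y_*=y/\ell$, \eqref{frame} also gives
\[
\dist\big(a_{y_*}\zeta_m(s)x_0,\,z(\sigma_m(s))\big)\ll r^2,\qquad
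\zeta_m'=(\sff+q^{(m)}\se)\zeta_m,\quad q^{(m)}=\sigma_m'^2\,q\circ\sigma_m .
\]
Note that $\|\zeta_m\|\le1/\ell$, and that $q^{(m)}$ and its derivative are bounded by $1$.

\emph{Step 2: the arcs often meet.}
Let $\lambda=y_*^{2/5}$, $L=y_*^{-3/5}$ and $\eta=1/(20K)$. By Lemma \ref{follow}, for $0\le\tau\le1$ the point $a_{y_*}\zeta_m(s+\lambda\tau)x_0$ is within $O(y_*^{1/5})=O(r^2)$ of $a_{1/L}h_\tau a_\lambda\zeta_m(s)x_0$. So by Fubini, for each $m$ there is a set of $s$ of measure at least $\eta$ on which
\[
a_\lambda\zeta_m(s)x_0\in W\big(a(\lambda)u(s)w_1,L,\eta\big).
\]
The set on the right does not depend on $m$. Apply Proposition \ref{few} with $k=\log(1/y)/(B\log K)$; this is at most $\log K$, so $2^k\le K$. The set is then covered by $N\le y^{-O(1/B)}$ balls of radius $1/L$. Their images under $a_\lambda^{-1}$ have diameter $O(1/L\lambda)=O(y_*^{1/5})$, which is less than $y^{1/6}$. Let
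\[
\Omega_{ml}=\{s\in[0,1]:\dist(\zeta_m(s)x_0,\zeta_l(s)x_0)\le y^{1/6}\}.
\]
By Cauchy--Schwarz,
\begin{equation}\label{often}
\sum_{m,l}|\Omega_{ml}|\ge\eta^2M^2/N .
\end{equation}

\emph{Step 3: different arcs cross.}
Let $m\ne l$. Since $q_1=0$, regularity gives $|q_2|\ge1/(2K)$, and
\[
\frac d{ds}\log\frac{q_2^{(m)}}{q_2^{(l)}}=\frac{4(b_l-b_m)}{(1+b_ms)(1+b_ls)}+O(K^{O(1)}\ell).
\]
This has constant sign and size at least $\ell$. So outside an interval of length $2\ell$ the logarithm has size at least $\ell^2$, and there $|q_2^{(m)}-q_2^{(l)}|\ge\ell^5$. The function $\Xi=\zeta_l^{-1}\zeta_m$ satisfies $\Xi'=\zeta_l^{-1}(q^{(m)}-q^{(l)})\se\,\zeta_m$. Thus $\|\Xi'\|\ge\ell^7$ outside that interval, and $\|\Xi''\|\ll\ell^{-2}$ everywhere.

If $s\in\Omega_{ml}$, then $\Xi(s)=g\gamma g^{-1}+O(\ell^{-2}y^{1/6})$ for some $\gamma\in\Gamma$, and necessarily $\|\gamma\|\le\ell^{-3}$. Applying \eqref{cross} to each such $\gamma$, we get
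\[
|\Omega_{ml}|\le2\ell+O(\ell^{-6d-23}y^{1/6})\le3\ell
\]
if $c_0$ is small. Now \eqref{often} yields
\[
y^{O(1/B)}\le\eta^2/N\le1/M+3\ell\le y^{c_0-O(1/B)},
\]
which is false for large $B$.
\end{proof}

This completes the induction step. Indeed, suppose that $\varphi$ is $Q_0$-regular, $x_0\in X(Q_0)$, $y=Q_0^{-A}$ and $\D(z)>1/Q_0$. Lemma \ref{test}(b) gives a null product with integral at least $1/Q$, where $Q=Q_0^{O(1)}\ge Q_0$. If $A/A'$ is large in terms of $d$ and $\kappa$, the induction hypothesis shows that this product involves all the factors. Propositions \ref{getsparse} and \ref{avoid}, with $K=Q^C$, $R=K^B$ and $r=R^{-C}$, then contradict each other.

In particular, if all factors have rank one, Theorem \ref{curves} holds for $a_y$ with an exponent $A_0(d,\kappa)$.

\begin{proof}[Proof of Theorem \ref{curves} for unequal rates]
We use induction on $d$. Let $y=y_1\ge\dots\ge y_d$ and let $x(t)$ be the translated curve. By Lemma \ref{test}(b) it suffices to show that $\int_Jf(x(t))\,dt$ is less than a prescribed power of $1/Q$ for null products $f=f_1(x_1)f_2(x')$ on $X$. Let $R$ be a large power of $Q$. If $y_1/y_d\le R^2$, then $x=b\,a_yu_\varphi x_0$ with $\|b\|\le R$, so $\D(x)\ll R^2y^{1/A_0}$.

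Otherwise, for $0\le\tau\le R$ we have $x(t+y_d\tau)=u_vx(t)$ with $v=\tau w(t)+O(QR^2y)$, where $w_j=\varphi_j'y_d/y_j$. Here $|w_1|\le Q/R^2$ and $|w_d|\ge1/Q$. Averaging over $\tau$ and using Cauchy--Schwarz, we get
\[
\int_Jf(x(t))\,dt\ll\frac QR+QR^2y+\Big(\int_JV(t,x'(t))\,dt\Big)^{1/2},
\]
where $V(t,x')=|R^{-1}\int_0^Rf_2(u_{\tau w(t)}x')\,d\tau|^2$ and $x'(t)$ is the projection of $x(t)$ to $X'$. The function $V$ is $R^{O(1)}$-Lipschitz, and $\mu(V(t,\cdot))\ll(Q/R)^\kappa$ by \eqref{m1}. Lemma \ref{test}(a) and the induction hypothesis finish the proof.
\end{proof}

\section{Arithmetic case: avoiding M\"obius relations}\label{s:arith}

From now on no factor has rank one, so $\Gamma$ is arithmetic \cite[Chapter IX]{Mar}. After passing to finite index, $\Gamma$ is the projection to $G$ of an arithmetic subgroup $\hat\Gamma$ of $\mathbf G(\R)=G\times G_c$. Here $\mathbf G$ is a semisimple $\Q$-group, $G_c$ is compact, and no proper $\Q$-subgroup contains $G$. We write $\hat\gamma\in\hat\Gamma$ for an element above $\gamma\in\Gamma$.

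Let $\hat{\mathfrak g}$ be the Lie algebra of $G\times G_c$. Let $V$ be the invariant complement of the $\mathbf G$-fixed vectors in $\mathrm{End}(\hat{\mathfrak g})$, and let $V_\Z\subset V_\Q$ be a $\hat\Gamma$-invariant lattice. No nonzero vector of $V_\Z$ is fixed by $G$. The space $V$ contains $\mathrm{ad}\,\hat{\mathfrak g}$. It also contains $\mathrm{Hom}(\mathfrak g_i,\mathfrak g_j)$ for $i\neq j$, where $\mathfrak g_j$ is the $j$th summand of $\mathfrak g$. We choose a $G_c$-invariant inner product on $V$ for which $\se$ is the adjoint of $\sff$, and we put $N=\dim V$.

We use the nondivergence theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM98} in the following form. Let $\psi:\R\to GL(V)$ be polynomial of bounded degree, and suppose that
\begin{equation}\label{KM}
\sup_{0\le\tau\le1}\|\psi(\tau)w\|\ge1\quad\text{for all }w=v_1\wedge\dots\wedge v_k\ne0\text{ with }v_i\in V_\Z .
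\end{equation}
Then the $\tau\in[0,1]$ for which $\psi(\tau)V_\Z$ has a nonzero vector shorter than $\epsilon$ have measure $O(\epsilon^\alpha)$, for a fixed $\alpha>0$.

Throughout this section $\varphi$ is $Q$-regular and $x_0=g_0\Gamma$ with $\|g_0\|\le Q$.

\begin{lemma}[Almost invariant vectors are rare]\label{lin}
There is $C=C(\Gamma)$ such that the following holds for $K\ge Q$ and $y\le K^{-C}$. The set $\mathcal N$ of $t$ for which $a_y\Phi(t)g_0V_\Z$ contains a vector $x\ne0$ with $\|x\|\le K$ and $\|\sff x\|\le K^{-C}$ has measure at most $1/K$. Outside $\mathcal N$ we have $z(t)\in X(K^{O(1)})$.
\end{lemma}
\begin{proof}
The last claim follows from reduction theory \cite{Borel}: if $g\Gamma\notin X(Y)$, then $\Ad g$ shrinks a nonzero integral vector of $\hat{\mathfrak g}$ to length $O(Y^{-c})$, for a fixed $c>0$.

Let $K_1=K^{1+2/\alpha}$. Let $b$ act on $\ker\sff\subset V$ by the scalar $1/K_1$, and on its orthogonal complement $\se V$ by $K_1^N$. Put $\lambda=y^{2/5}$, $L=y^{-3/5}$ and
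\[
\psi_t(\tau)=b\,a_{1/L}h_\tau a_\lambda\Phi(t)g_0 .
\]
If $t+\lambda\tau\in\mathcal N$ with $0\le\tau\le1$, and $C$ is large, then Lemma \ref{follow} shows that $\psi_t(\tau)V_\Z$ has a nonzero vector of length $O(K/K_1)$. When $\psi_t$ satisfies \eqref{KM}, such $\tau$ have measure $O(K^{-2})$. By Fubini, it suffices to show that \eqref{KM} fails only for a set of $t$ of measure $O(K^{-2})$.

Suppose it fails for $t$ and $w$. Then $w$ is not fixed by $G$. For otherwise it would represent a rational $G$-invariant subspace. On this subspace $G$, and hence $\se$, acts nontrivially, so it meets $\se V$. This gives $\|\psi_t(\tau)w\|=\|bw\|\ge K_1\|w\|>1$.

Put $w(t)=\Phi(t)g_0w$. We have $\|a_{1/L}h_\tau a_\lambda w(t)\|\le K_1^N$ for $0\le\tau\le1$. In an irreducible representation of $H$ of dimension $m+1$,
\[
\sup_{0\le\tau\le1}\|a_{1/L}h_\tau a_\lambda x\|\gg L^{m/2}\|a_\lambda x\|\gg(L\lambda)^{m/2}\|x\|=y^{-m/10}\|x\| .
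\]
Write $w(t)=w_0(t)+\chi(t)$, with $w_0$ fixed by $H$ and $\chi$ in the invariant complement. It follows that $\|w\|\le K^{O(1)}$ and $\|\chi(t)\|\le\epsilon:=K^{O(1)}y^{1/10}$. Here and below the exponents do not depend on $C$.

We claim that $\|\chi'(t)\|\ge K^{-O(1)}$. The vector $q\se\,w_0$ has nonzero weight for $H$, so \eqref{frame} gives $\chi'(t)=q\se\,w_0+O(K^{O(1)}\epsilon)$. Let $\beta=\|q\se\,w_0\|$. The vector $w_0$ is killed by $\se$ and $\sff$, and we have $[q\se,\sff]=q\sh$ and $[q\sh,q^l\se]=2q^{l+1}\se$. Hence $\|q^l\se\,w_0\|\le K^{O(1)}\beta$ for $0\le l<d$. The $q_j$ are $1/(2Q)$-separated. Inverting a Vandermonde matrix and bracketing twice with $\sff$, we get $\|Yw_0\|\le K^{O(1)}\beta\|Y\|$ for all $Y\in\mathfrak g$. Therefore
\[
\|Yw\|\le K^{O(1)}(\beta+\epsilon)\|Y\|\qquad(Y\in\mathfrak g).
\]
On the other hand, $\mathfrak g$ has a basis acting by matrices with algebraic entries, and $w$ is integral and not fixed by $G$. By Liouville's inequality, $\|Yw\|\ge K^{-O(1)}$ for some $Y$ in this basis. So $\beta\ge K^{-O(1)}$, which proves the claim.

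There are $K^{O(1)}$ possible $w$, and for each of them $\|\chi''\|\le K^{O(1)}$ on $I$. By \eqref{cross}, the exceptional $t$ have measure at most $K^{O(1)}y^{1/10}\le K^{-2}$.
\end{proof}

\begin{proposition}[No concentration near a M\"obius relation]\label{noconc}
There is $c_1=c_1(\Gamma)>0$ such that the following holds if $y\le\delta$ and $Q\le\delta^{-c_1}$. For $i\ne j$ and $m\in SL_2(\R)$, let $\E$ be the set of $t$ such that $z(t)=g\Gamma$ for some $g$ with
\[
\|g\|\le\delta^{-c_1},\qquad\|g_j^{-1}g_i-m\|\le\delta .
\]
Then $|\E|\le\delta^{c_1}$.
\end{proposition}
\begin{proof}
Suppose not. Let $\iota\in V$ be the identity map $\mathfrak g_i\to\mathfrak g_j$, which is fixed by $H$. Let $v_0\in V$ be the map $\Ad m:\mathfrak g_i\to\mathfrak g_j$, so that $\|v_0\|\gg1$. Put $\Theta_0=\delta^{-c_1}$ and $\Theta_{l+1}=\Theta_l^B$, where $B$ is large and $c_1$ is chosen after $B$. Every $g$ as in the statement satisfies $g^{-1}\iota=v_0+O(\Theta_0^{O(1)}\delta)$.

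Let $V_l$ be the subspace fixed by all $\hat\gamma$ with $\|\gamma\|\le\Theta_l$ and $\|\hat\gamma v_0-v_0\|\le\sqrt\delta$. It is cut out by at most $N$ integral linear forms of size $\Theta_l^{O(1)}$, each of which is $O(\sqrt\delta)$ at $v_0$. For $l\le N+1$, Cramer's rule shows first that $V_l\ne0$, and then that $V_l$ contains a nonzero $v\in V_\Z$ with $\|v\|\le\Theta_l^{O(1)}$. The spaces $V_l$ decrease, so $V_l=V_{l+1}$ for some $l\le N$. Fix this $l$ and $v$, and put $\Theta=\Theta_l$ and $\Sigma=\Theta^{B-3}$.

Cut $I$ into intervals of length $y\Sigma$, and discard those in which $\E$ has measure less than $y\Sigma/(4\Theta)$. What remains of $\E$ has measure at least $1/(2\Theta)$. Let $t$ be in it, with lift $g$. Then $t+y\tau\in\E$ for a set of $\tau\in[-\Sigma,\Sigma]$ of measure $\gg\Sigma/\Theta$. By Lemma \ref{follow}, the lift attached to $t+y\tau$ is $\tilde g=\omega h_\tau g\gamma$, with $\|\omega-1\|\le\delta$ and $\|\gamma\|\le\Theta^B$. Since $h_\tau$ fixes $\iota$ and $G_c$ fixes $v_0$, we get $\|\hat\gamma v_0-v_0\|\le\Theta^{O(B)}\delta\le\sqrt\delta$. Hence $\hat\gamma v=v$, and
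\[
\|h_\tau gv\|=\|h_\tau g\hat\gamma v\|=\|\omega^{-1}\tilde gv\|\le\Theta^{O(1)} .
\]
The vector $h_\tau gv$ is a polynomial in $\tau$, so Remez's inequality gives $\|\sff gv\|\le\Theta^{O(1)}/\Sigma$. Also $\|gv\|\le\Theta^{O(1)}$, and up to an element of $G_c$ the vector $gv$ lies in $a_y\Phi(t)g_0V_\Z$. These exponents do not depend on $B$. For large $B$ this contradicts Lemma \ref{lin} with $K=\Theta^{O(1)}$.
\end{proof}

\section{Sets containing many circles}

View $\mathbb P^1=\R/\pi\Z$ as the set of lines of row vectors in $\R^2$. Each $g\in G$ defines a \emph{circle}
\[
v_g(\tau)=\big(\R\,(\tau,1)g_j\big)_{j\le d}\in(\mathbb P^1)^d .
\]
Thus $v_g(\tau)$ records the bottom rows of $h_\tau g$. Partition $(\mathbb P^1)^d$ into equal cubes of side $\asymp\delta$, called cells, and let $[v]$ be the cell of $v$. We write $\Ent$ for Shannon entropy.

\begin{proposition}[Independent triples force a M\"obius relation]\label{circles}
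Let $d\ge2$. There is $c_2=c_2(d,\kappa)>0$ such that the following holds for $\log(1/\delta)\le K\le\delta^{-c_2}$. Let $\mathsf I$ be a random variable, and let $g\in G$ be a function of $\mathsf I$ with $\|g\|\le K$. Given $\mathsf I$, let $\tau_1,\dots,\tau_4\in[0,1]$ be independent and identically distributed, with density at most $K$. Put $V_l=[v_g(\tau_l)]$ and suppose that
\[
\Ent(V_1)\le(d-\kappa/4)\log(1/\delta),\qquad\Ent(V_1,V_2,V_3)\ge3\Ent(V_1)-\log K .
\]
Then there are $i\ne j$ and $m\in SL_2(\R)$ such that $\|g_j^{-1}g_i-m\|\le\delta^{c_2}$ with probability at least $K^{-O(1)}$.
\end{proposition}
\begin{proof}
Let $\nu$ be the law of $v_g(\tau_1)$. Each of its $d$ marginals has density at most $K^{O(1)}$. For $p\in(\mathbb P^1)^d$ define the inversion $w_p(v)=(\cot(v_j-p_j))_j\in\R^d$.

\emph{Step 1: inverting at a point.}
If $p=v_g(\tau_3)$, then $w_p(v_g(\tau))$ is an affine function of $1/(\tau-\tau_3)$. With $x_l=1/(\tau_l-\tau_3)$ we therefore have
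\begin{equation}\label{line}
w_p(v_g(\tau_1))+r\,w_p(v_g(\tau_2))=(1+r)\,w_p(v_g(\tau_4)),\qquad r=\frac{x_1-x_4}{x_4-x_2}.
\end{equation}
Let $\mathcal G$ be the event that the $\tau_l$ are $K^{-2}$-separated and $\nu(V_4)\ge\nu(V_1)\ge\delta^{d-\kappa/8}$. By Markov's inequality, $\nu(V_1)\ge\delta^{d-\kappa/8}$ with probability $\gg1$. By Jensen's inequality and symmetry, $\mathbb P(\mathcal G)\gg1$.

Call a triple of cells \emph{good} if it arises from a value of $(\mathsf I,\tau_1,\tau_2,\tau_3)$ given which $\mathcal G$ has probability at least $\mathbb P(\mathcal G)/2$. Then $(V_1,V_2,V_3)$ is good with probability $p_0\gg1$. Its law has relative entropy at most $\log K$ with respect to the product of its marginals. Hence $p_0\log(1/\nu^3(\text{good}))\le\log2K$, and so $\nu^3(\text{good})\ge K^{-O(1)}$. By dyadic pigeonholing, this remains true if we also require the first cell to have mass in $[\theta,2\theta]$, for some $\theta\ge\delta^{d-\kappa/8}$. Put $D=\theta\delta^{-d}\ge\delta^{-\kappa/8}$.

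For $p$ in a set $\mathcal P$ with $\nu(\mathcal P)\ge K^{-O(1)}$, the pairs $(v,v')$ for which $([v],[v'],[p])$ is such a triple have $\nu^2$-measure at least $K^{-O(1)}$. Fix $p\in\mathcal P$. On $\mathcal G$, all terms of \eqref{line} are $K^{O(1)}$, and $r$ is a M\"obius function of $\tau_4$ with derivative of size at least $K^{-O(1)}$. So for each such pair there is a set of $r\in[-K_1,K_1]$, with $K_1=K^{O(1)}\ge K$, of measure at least $K^{-O(1)}$, on which
\[
w_p(v)+r\,w_p(v')\in\mathcal A_r .
\]
Here $\mathcal A_r$ is the union of the balls of radius $K^{O(1)}\delta$ around the points $(1+r)w_p(v'')$, where $v''$ runs over the centres of the cells of mass at least $\theta$. Thus $|\mathcal A_r|\le K^{O(1)}/D$.

\emph{Step 2: a hyperplane.}
Spread the mass of each cell of mass in $[\theta,2\theta]$ uniformly over that cell, and push forward by $w_p$. Since $|\cot'|\ge1$, this gives a density $\phi\ll D$ with $\int\phi\le1$. Let $\varsigma$ be the image of $\nu$ under $w_p$, and let $\varsigma_r$ be its dilate by $r$. Step 1 says that $\int_{-K_1}^{K_1}\int_{\mathcal A_r}\phi*\varsigma_r\ge K^{-O(1)}$. By Cauchy--Schwarz and Plancherel,
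\[
\int_{\R^d}|\hat\phi(\zeta)|^2\int_{-K_1}^{K_1}|\hat\varsigma(r\zeta)|^2\,dr\,d\zeta\ge K^{-O(1)}D .
\]
The ball $|\zeta|\le D^{1/2d}$ contributes only $O(K_1\sqrt D)$, and $\int|\hat\phi|^2\ll D$. So the inner integral is at least $K^{-O(1)}$ for some $\zeta$ outside this ball. Inserting the weight $e^{-\pi r^2/K_1^2}$, we obtain
\[
\iint e^{-\pi K_1^2(\zeta\cdot(w-w'))^2}\,d\varsigma(w)\,d\varsigma(w')\ge K^{-O(1)} .
\]
The pairs with $|\zeta\cdot(w-w')|>1$ contribute a negligible amount. With $\xi=\zeta/|\zeta|$ and $c=\kappa/(16d)$, there is thus $\xi_0\in\R$ such that
\[
\nu\{v:|\xi\cdot w_p(v)-\xi_0|\le\delta^c\}\ge K^{-O(1)} .
\]

\emph{Step 3: circles near the hyperplane.}
Keep $p$ fixed and let $g$ be random. With probability at least $K^{-O(1)}$, we have $|\xi\cdot w_p(v_g(\tau))-\xi_0|\le\delta^c$ for a set of $\tau\in[0,1]$ of measure at least $K^{-O(1)}$. Represent $p_j$ by a unit vector, and for $x\in\R^2$ put $A_j(x)=\langle xg_j,p_j\rangle$ and $B_j(x)=\det(p_j,xg_j)$. The coordinates of $w_p(v_g(\tau))$ are the values of $A_j/B_j$ at $x=(\tau,1)$. By Remez's inequality, the form
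\[
\sum_j\xi_jA_j\prod_{i\ne j}B_i-\xi_0\prod_iB_i
\]
has coefficients at most $K^{O(1)}\delta^c$. Choose $j$ with $|\xi_j|\gg1$ and evaluate at $x=p_jg_j^{-1}$, where $A_j=1$ and $B_j=0$. We find $i\neq j$ with
\begin{equation}\label{inc}
|\det(p_i,\,p_jg_j^{-1}g_i)|\le\delta^{c/d}.
\end{equation}

This holds for every $p\in\mathcal P$. So for some fixed $i\ne j$, \eqref{inc} holds with probability at least $K^{-O(1)}$ when $p$ has law $\nu$ and is independent of $g$. By H\"older's inequality, the same is true simultaneously for three independent points $p$ and one $g$. As the marginals of $\nu$ have density at most $K^{O(1)}$, we may also require the three $p_j$ to be $K^{-O(1)}$-separated. Fix three such points for which the probability over $g$ is at least $K^{-O(1)}$. An element of $SL_2(\R)$ is determined up to sign by the images of three lines. So \eqref{inc} determines $g_j^{-1}g_i$ up to sign and an error $K^{O(1)}\delta^{c/d}\le\delta^{c_2}$.
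\end{proof}

\section{Arithmetic case: entropy}\label{s:entropy}

Suppose that Theorem \ref{curves} fails for a lattice with no factor of rank one. Then there is a sequence of counterexamples with $T=1/y\to\infty$, $Q=T^{o(1)}$ and $\D(z)>1/Q$. We may assume that $Q\ge\log T$. For $1/2\le s\le1$ put
\[
z_s(t)=a_{T^{-s}}\Phi(t)x_0 .
\]
After shrinking $I$, we have $\int_If(z_1(t))\,dt\ge1/Q$ for some $f$ with $\mu(f)=0$ and $\|f\|\le2$.

Among the intervals obtained from $I$ by repeated bisection, remove all those on which the mean of $f\circ z_1$ is less than $1/(2Q)$. The maximal removed intervals are disjoint, so the remaining set has measure at least $1/(4Q)$. Next remove the sets $\mathcal N$ of Lemma \ref{lin}, with $K=Q^3$, for each power of two $y\in[T^{-1},T^{-1/2}]$. We are left with a set $\E$ such that $|\E|\gg1/Q$ and
\[
z_s(t)\in X(Q^{O(1)})\qquad\text{for all }t\in\E,\ 1/2\le s\le1 .
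\]

Let $t$ be uniformly distributed in $\E$. For a random variable $Y$ with $T^{O(1)}$ values, let $\HH(Y)$ be the limit of $\Ent(Y)/\log T$ along a fixed nonprincipal ultrafilter, and similarly for conditional entropies. We say that $Y$ \emph{almost determines} $Y'$ if, outside an event of probability $o(1)$, each value of $Y$ is compatible with $T^{o(1)}$ values of $Y'$. Then $\HH(Y'\mid Y)=0$. Two variables are \emph{equivalent} if each almost determines the other. We write $[\,\cdot\,]_\rho$ for rounding to precision $T^{-\rho}$, and we keep $0<\rho\le1/5$.

Let $Z_s^\rho$ be a point nearest to $z_s(t)$ in a maximal $T^{-\rho}$-separated subset of $X$, and put
\[
F(s,\rho)=\HH(Z_s^\rho).
\]
A \emph{lift} of $z_s(t)$ now means a representative $g\in G$ of norm $T^{o(1)}$. Since $\Gamma$ has $T^{o(1)}$ elements of such norm, $Z_s^\rho$ is equivalent to $[g]_\rho$ for any choice of lifts. Clearly $F(s,\rho)\le3d\rho$ and $0\le F(s,\rho+\eta)-F(s,\rho)\le3d\eta$. Also $Z_s^{\rho+\eta}$ almost determines $Z_{s\pm\eta}^\rho$. Hence $F$ is Lipschitz.

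\begin{lemma}[Entropy deficit]\label{deficit}
$F(1-\rho,\rho)\le(3d-\kappa)\rho$.
\end{lemma}
\begin{proof}
For $t\in\E$, take a bisection interval containing $t$ with length between $T^{\rho-1}/2$ and $T^{\rho-1}$. By the choice of $\E$ and Lemma \ref{follow}, there is one of $O(Q^2)$ fixed intervals $J\subset[-1,1]$, with $|J|\gg1$, such that
\[
\int_Jf(a_{T^{-\rho}}h_\tau w)\,d\tau\gg1/Q
\]
for $w=z_{1-\rho}(t)$. The same then holds for all $w$ within $T^{-\rho}Q^{-2}$ of this point. By \eqref{m2} and Chebyshev's inequality, the set of all such $w$ has measure $O(Q^4T^{-\kappa\rho})$. Each of these balls has measure at least $T^{-3d\rho-o(1)}$. So $Z_{1-\rho}^\rho$ takes at most $T^{(3d-\kappa)\rho+o(1)}$ values.
\end{proof}

For a given $s$ we use the following coupling. Cut $\R$ into intervals of length $T^{-s}$ and let $\mathsf I$ be the one containing $t$. The intervals in which $\E$ has density less than $Q^{-2}$ have total probability $o(1)$, so we can delete them without changing any $\HH$. Given $\mathsf I$, let $t_1=t,t_2,t_3,t_4$ be independent and uniform in $\E\cap\mathsf I$. They all have the same law. Their relative positions $\tau_l\in[0,1]$ in $\mathsf I$ have conditional density at most $Q^2$, and they are $Q^{-3}$-separated with probability $1-o(1)$. By Lemma \ref{follow}, there is $g=g(\mathsf I)$ of norm $T^{o(1)}$ such that
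\begin{equation}\label{lift}
z_s(t_l)\text{ has a lift }h_{\tau_l}g+O(T^{-1+o(1)}).
\end{equation}
The error here is negligible at all the scales we use.

\begin{lemma}[Forward and backward entropy]\label{twoineq}
For $0<2\eta<\rho\le1/10$ and $s+\eta\le1$,
\begin{align}
3\,\HH(Z_{s+\eta}^\rho\mid Z_s^\rho)&\ge F(s,\rho+\eta)-F(s,\rho),\label{fwd}\\
3\,\HH(Z_s^\rho\mid Z_{s+\eta}^\rho)&\le F(s,\rho)-F(s,\rho-\eta).\label{bwd}
\end{align}
Consequently $F(s,\rho)$ is nondecreasing in $s$ for $\rho\le1/10$.
\end{lemma}
\begin{proof}
Let $\sigma_l=\tau_l-\tau_1$ for $l\le3$, and $\sigma=(\sigma_2,\sigma_3)$. Given any one of $t_1,t_2,t_3$, the variable $\sigma\in[-1,1]^2$ has density at most $Q^4$. Its mutual information with that $t_l$ is therefore $O(\log Q)$. So conditioning on $\sigma$ changes no $\HH$ that involves only functions of a single $t_l$. We condition on $\sigma$ from now on.

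Let $\eta<\rho'\le\rho$ and $Z=Z_s^{\rho'}(t_1)$. Write $z_s(t_1)=\exp(Y)Z$ with $Y\ll T^{-\rho'}$, and let $p$ be the polynomial attached to $Y$. By \eqref{lift}, the three variables $Z_s^{\rho'}(t_l)$ are equivalent, and given $Z$, each $Z_s^{\rho''}(t_l)$ with $\rho''\ge\rho'$ is equivalent to $[p]_{\rho''}$. Up to a negligible error,
\[
z_{s+\eta}(t_l)=\exp\big(\Ad(a_{T^{-\eta}}h_{\sigma_l})Y\big)\,a_{T^{-\eta}}h_{\sigma_l}Z ,
\]
and the exponent is $o(1)$. By \eqref{ad}, given $Z$, the variable $Z_{s+\eta}^\rho(t_l)$ therefore almost determines $[p(\sigma_l)]_{\rho+\eta}$ and $[p'(\sigma_l)]_\rho$.

Take $\rho'=\rho$. By Lagrange interpolation, the three values $[p(\sigma_l)]_{\rho+\eta}$ almost determine $[p]_{\rho+\eta}$. Subadditivity of entropy gives \eqref{fwd}.

Now take $\rho'=\rho-\eta$ and write $p(\tau)=\sum_{l\le3}\beta_l(\tau-\sigma_l)^2$ with $\beta_l\in\R^d$. Then $[p]_\rho$ is equivalent to $([\beta_l]_\rho)_{l\le3}$. The values $p(\sigma_l)$ and $p'(\sigma_l)$ determine the $\beta_i$ with $i\ne l$. So $Z_{s+\eta}^\rho(t_l)$ almost determines $Z$ and these two $[\beta_i]_\rho$. Hence
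\[
\HH\big(Z_s^\rho(t_l)\mid Z_{s+\eta}^\rho(t_l)\big)\le\HH\big([\beta_l]_\rho\mid([\beta_i]_\rho)_{i<l},Z,\sigma\big).
\]
Summing over $l\le3$ with the chain rule gives \eqref{bwd}.

The difference of the two conditional entropies in the statement is $F(s+\eta,\rho)-F(s,\rho)$. Subtract \eqref{bwd} from \eqref{fwd}, divide by $\eta$ and let $\eta\to0$. We find that $\partial_sF\ge0$ wherever $F$ is differentiable. As $F$ is Lipschitz, it is nondecreasing in $s$.
\end{proof}

For $1/2\le s<1$ define
\[
k(s)=\liminf_{\rho\to0}\frac{F(s,\rho)}{3\rho},\qquad\Lambda(s,\rho)=\HH\big([v_g(\tau_1)]_\rho\big),
\]
where $g$ is as in \eqref{lift}. By Lemmas \ref{deficit} and \ref{twoineq}, $k$ is nondecreasing and $k\le d-\kappa/3$.

\begin{lemma}[Entropy of points on a circle]\label{ends}
For $\rho\le1/10$ and $s+\rho<1$,
\[
\Lambda(s,\rho)\le\rho\,k(s+\rho),\qquad\HH\big(([v_g(\tau_l)]_\rho)_{l\le3}\big)\ge F(s,\rho).
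\]
\end{lemma}
\begin{proof}
Let $\eta=\rho/n$ for an integer $n$, and let $2\eta<\rho'\le1/10$. Choose lifts $g^{(i)}$ of $z_{s+i\eta}(t)$ for $0\le i\le n$, with $g^{(0)}$ as in \eqref{lift}. Write $g^{(i+1)}=a_{T^{-\eta}}g^{(i)}\gamma_i$. Since $\eta<\rho'$, two values of $\gamma_i$ compatible with the same $[g^{(i)}]_{\rho'}$ differ on the right by an element of norm $T^{o(1)}$. So $(Z_{s+i\eta}^{\rho'})_{i\le n}$ almost determines
\[
(\gamma_0\cdots\gamma_{n-1})^{-1}=(g^{(n)})^{-1}a_{T^{-\rho}}\,g^{(0)} .
\]
In each coordinate, the longer row of this matrix makes an angle at most $T^{-\rho+o(1)}$ with the line of the bottom row of $g^{(0)}$. Thus these variables almost determine $[v_g(\tau_1)]_\rho$. By the chain rule, starting from $i=n$, and by \eqref{bwd},
\[
\Lambda(s,\rho)\le3d\rho'+\frac13\sum_{i<n}\big(F(s+i\eta,\rho')-F(s+i\eta,\rho'-\eta)\big).
\]
Average over $\rho'=3\eta,4\eta,\dots$ up to a small $\rho_0$. The sums telescope. Using the monotonicity of $F$ and letting $n\to\infty$, we get
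\[
\Lambda(s,\rho)\le3d\rho_0+\rho\,\frac{F(s+\rho,\rho_0)}{3\rho_0}.
\]
Letting $\rho_0\to0$ proves the first inequality.

Let $Y=([g_1^{-1}g_j]_\rho)_{j\le d}$, a function of $\mathsf I$. Together with $[u(\tau_1)g_1]_\rho$ it almost determines $Z_s^\rho$, so $\HH(Y)\ge F(s,\rho)-3\rho$. The matrix $g_1^{-1}g_j$ maps the first coordinate of $v_g(\tau)$ to the $j$th. So the triple $([v_g(\tau_l)]_\rho)_{l\le3}$ almost determines $Y$. Given $\mathsf I$, the triple has entropy $3\rho$, because the $\tau_l$ are independent with density $T^{o(1)}$. Its entropy is thus at least $\HH(Y)+3\rho\ge F(s,\rho)$.
\end{proof}

We can now reach a contradiction. Let $s\in(1/2,1)$ be a point of continuity of the monotone function $k$, and let $\epsilon>0$ be small in terms of $\Gamma$. Fix $\rho>0$ so small that $k(s+\rho)\le k(s)+\epsilon$ and $F(s,\rho)\ge3(k(s)-\epsilon)\rho$. By Lemma \ref{ends},
\[
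\Lambda(s,\rho)<(d-\kappa/4)\rho,\qquad\HH\big(([v_g(\tau_l)]_\rho)_{l\le3}\big)\ge3\Lambda(s,\rho)-6\epsilon\rho .
\]
So for infinitely many $T$ in our sequence, Proposition \ref{circles} applies with $\delta=T^{-\rho}$ and $K=\delta^{-7\epsilon}$. By \eqref{lift}, it gives $i\ne j$, a matrix $m$, and a set of $t$ of measure at least $\delta^{O(\epsilon)}$ for which $z_s(t)$ has a lift $\tilde g$ with $\|\tilde g_j^{-1}\tilde g_i-m\|\le2\delta^{c_2}$. For small $\epsilon$ this contradicts Proposition \ref{noconc}, applied with $y=T^{-s}$ and with $2\delta^{c_2}$ in place of $\delta$.

Thus Theorem \ref{curves} holds when no factor has rank one. The induction begun in Section \ref{s:sparse} extends it to every lattice, and Theorems \ref{main} and \ref{prod} follow. \qed

\end{document}
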